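\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}\newcommand{\La}{\Lambda}\newcommand{\g}{\gamma}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}\newcommand{\ff}{\mathfrak f}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\tr}{tr}

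\begin{document}

\title[On Length Sets of Teichm\"uller Curves]{On Length Sets of Teichm\"uller Curves and Cusped Triangle Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid asked whether hyperbolic manifolds with the same length spectrum must be commensurable, and proved this for arithmetic surfaces. We answer the question affirmatively for all cusped surfaces with a modular embedding. These include all Teichm\"uller curves and all finite covers of cusped triangle orbifolds. The set of lengths, without multiplicities, already suffices.
\end{abstract}
\maketitle

\section{Introduction}

Let $M=\G\backslash\bH$ be a hyperbolic surface of finite area, with cone points allowed, where $-I\in\G<\SL_2(\R)$. A hyperbolic $\g\in\G$ gives a closed geodesic, not necessarily primitive, whose length satisfies
$$2\cosh(\ell(\g)/2)=|\tr\g|.$$
We write $\cL(M)$ for the set of these lengths. Two surfaces are {\it commensurable} if their groups, after a conjugation in $\GL_2(\R)$, share a subgroup of finite index.

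The isospectral surfaces of Vign\'eras \cite{Vi} and Sunada \cite{Su} are commensurable by construction. Reid \cite{Re2} asked whether equal length spectra always force commensurability; see also \cite[Question 1.1]{FM}, and \cite{PR2} for the version without multiplicities. The answer is yes for arithmetic surfaces \cite{Re1}, arithmetic $3$-manifolds \cite{CHLR}, and many other arithmetic locally symmetric spaces \cite{PR1}. Two examples show what changes when arithmeticity is dropped.

\medskip\noindent{\bf Example 1:}
Suppose that $M$ has the length set of the modular surface. This does not determine $M$, or even its area, since infinitely many finite index subgroups of $\SL_2(\Z)$ have every integer as a trace \cite{La}. It does show that the traces of $\G$ are integers, and that the quaternion algebra spanned by $\G$ is split. For an arithmetic group, this algebra determines the commensurability class.

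\medskip\noindent{\bf Example 2:}
The triangle groups $(2,5,\infty)$ and $(3,5,\infty)$ both have algebraic integers as traces, invariant trace field $\Q(\sqrt5)$, and split invariant quaternion algebra. But they are maximal \cite{Si} and nonarithmetic, and hence incommensurable by Margulis's commensurator theorem. The invariants of Example 1 cannot tell a finite cover of one from a finite cover of the other. Nor can they separate the Teichm\"uller curves of \cite{Mc1} attached to different orders of one quadratic field.

\medskip
Recall that the invariant trace field of $\G$ is $k=\Q(\tr^2\g:\g\in\G)$. The groups of Example 2 have the following structure \cite{CW,SW}.

\begin{Def}\label{def:mod}
A cusped surface $M$ has a {\bf modular embedding} if $k$ is a totally real number field, all traces are algebraic integers, and, after conjugation, there is a finite index subgroup $\G_1<\G$ contained in $\SL_2(k)$ with this property: for each $\sigma:k\to\R$, some holomorphic or antiholomorphic $F_\sigma:\bH\to\bH$ satisfies $F_\sigma(\g z)=\g^\sigma F_\sigma(z)$ for all $\g\in\G_1$.
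\end{Def}

This depends only on the commensurability class. It holds for cusped triangle groups by Cohen--Wolfart \cite{CW}, and for lattice Veech groups, which uniformize Teichm\"uller curves, by M\"oller \cite[Corollary 2.11]{Mo}. Such a surface is arithmetic exactly when $k=\Q$ \cite{Ta}.

\begin{thm}\label{thm:main1}
Let $M$ be a cusped hyperbolic surface of finite area with a modular embedding. Every hyperbolic surface $M'$ of finite area with $\cL(M')=\cL(M)$ is commensurable with $M$.
\end{thm}

\begin{cor}
Reid's question has a positive answer for every Teichm\"uller curve and every finite cover of a cusped triangle orbifold. In particular, the set of stretch factors of the affine pseudo-Anosov maps of a Veech surface determines the commensurability class of its Veech group.
\end{cor}

\begin{rmk}
Kucharczyk \cite{Ku} proved a marked rigidity theorem for groups with modular embeddings: an isomorphism between two of them which respects congruence subgroups is a conjugation. In Theorem \ref{thm:main1} no map between the groups is given. Wolpert's theorem \cite{Wo} that a generic closed surface is determined by its spectrum uses multiplicities, and says nothing about special surfaces such as ours.
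\end{rmk}

\begin{rmk}
We do not settle Reid's question for all surfaces. The proof needs a cusp, integral traces, and one map $F_\sigma$ which strictly decreases lengths. In particular, it does not cover cocompact triangle groups.
\end{rmk}

\subsection{Methods}\

One inclusion between the length sets is enough, and it may have exceptions. We deduce Theorem \ref{thm:main1} from the following statement.

\begin{thm}\label{thm:main2}
Let $M$ be as in Theorem \ref{thm:main1} and nonarithmetic. Let $M'$ be a cusped surface of finite area whose invariant trace field contains that of $M$. If
\begin{equation}\label{eq:hyp}
\#\{\ell\in\cL(M')\setminus\cL(M):\ell\le R\}=o(e^{R/2}),\qquad(R\to\infty)
\end{equation}
then $M'$ is commensurable with $M$.
\end{thm}

Write $M'=\La\backslash\bH$. A parabolic element yields arithmetic progressions of traces, as used in \cite{Sc,GL}, and Kontorovich--Zhang \cite{KZ} insert it twice in a word to get a binary quadratic polynomial. We insert it $m$ times, and get a multilinear polynomial $Q(x)$ whose values are traces of $\La$. These values are comparable in size to their Galois conjugates.

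In $\G$, such traces are rare. By Schwarz--Pick, conjugation shrinks traces \cite{SW}, and it shrinks them by a bounded factor only if the geodesic spends bounded time outside the cusps. This mechanism is due to McMullen \cite{Mc2,Mc3}. It leads to finitely many equations $Q(x)=P(y)$, with $P$ multilinear. A counting argument shows that almost all solutions come from polynomial identities, and each identity conjugates a word in $\La$, letter by letter, to a word in $\G$.

The main difficulty is that the conjugating matrices could have arbitrarily large denominators. We control them by choosing $x$ in residue classes for which the word is elliptic at every small prime. Finally, we show that one pair of conjugators serves for a positive proportion of $\La$, and this forces commensurability.

\subsection*{Outline}\

In \S\ref{sec:prelim} we introduce the trace polynomials and classify the identities between them. The lemmas needed at the real places are proved in \S\ref{sec:arch}, and the arithmetic ones in \S\ref{sec:arith}. We bound the denominators of the conjugators in \S\ref{sec:local}, and prove both theorems in \S\ref{sec:global}.

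\subsection*{Notation}\

We put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, and write $\cO$ for the ring of integers of $k$. A polynomial is multilinear if it has degree at most one in each variable, and its top coefficient is that of the product of all its variables. An embedding $\tau$ of $k$ acts on coefficients, and is written as an exponent. Implied constants may depend on the groups and on polynomials that have been fixed.

\section{Preliminaries}\label{sec:prelim}

Until \S\ref{sec:last} we assume the hypotheses of Theorem \ref{thm:main2}. We use some standard facts from \cite[Chapter 3]{MR}. The subgroup generated by the squares of a lattice has finite index, and spans a quaternion algebra over the invariant trace field. The field and the algebra are commensurability invariants. The algebra is split if there is a cusp. We make the following reductions.

\begin{itemize}
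\item {\it The group $\La$ has integral traces and invariant trace field $k$.} Conjugate so that $u(1)\in\La$. If $g\in\La$ has lower left entry $c\ne0$, then \eqref{eq:hyp} gives $\tr^2(gu(x))=(\tr g+cx)^2\in\cO$ for a set of integers $x$ of density one. So this polynomial has coefficients in $k$. Its integrality is then a periodic condition on $x$, and holds at $x=0$. If $c=0$, then $\tr g=\pm2$.

\item {\it Both groups lie in $\SL_2(k)$.} Conjugate the squares of each group into $\SL_2(k)$, and replace each group by its intersection with $\SL_2(k)$. An element $\g$ of the original $\G$ with $\tr\g\in k^\times$ survives, since $\g=(\g^2+I)/\tr\g$. Hence \eqref{eq:hyp} still holds. Since the traces are integral, the entries of both groups have bounded denominators.

\item {\it Cusps.} After a conjugation in $\GL_2(k)$, the stabilizer of $\infty$ in $\La$ is $\pm u(\Z)$. For each cusp $\fa$ in a set of representatives for $\G$, choose $S_\fa\in\GL_2(k)$ of positive determinant so that the stabilizer of $\fa$ is $\pm S_\fa u(\Z)S_\fa^{-1}$. Put
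$$\G_{\fa\fb}:=S_\fa^{-1}\G S_\fb.$$

\item {\it The embedding.} Fix $\sigma\neq\mathrm{id}$. The map $F=F_\sigma$ is not an isometry, as otherwise $\sigma$ would fix $\tr^2\g$ for all $\g\in\G_1$. By Schwarz--Pick,
\begin{equation}\label{eq:SP}
\|dF_z\|<1\qquad\text{for all }z\in\bH.
\end{equation}
\end{itemize}

\subsection{Setup of the Trace Polynomials}\

For $b=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)\in\GL_2(k)$ with $c=c(b)\ne0$, put
$$\alpha(b)=a/c,\qquad\beta(b)=d/c,\qquad\vep(b)=\det b/c^2.$$
Then
\begin{equation}\label{eq:bruhat}
b=c\,u(\alpha)\begin{pmatrix}0&-\vep\\1&0\end{pmatrix}u(\beta),\qquad bz=\alpha-\frac{\vep}{z+\beta}.
\end{equation}
A {\bf chain} in $\G$ is a cyclic sequence of letters $b_j\in\G_{\fa_{j-1}\fa_j}$, $j\in\Z/r$, with all $c(b_j)\ne0$. Its polynomial is
$$P(y)=\tr\big(b_1u(y_1)\cdots b_ru(y_r)\big).$$
This is multilinear with top coefficient $\kappa=\prod c(b_j)\neq0$, and its values on $\Z^r$ are traces of $\G$. Put
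$$\theta_j(b)=\beta(b_j)+\alpha(b_{j+1}),\qquad\tilde y_j=y_j+\theta_j(b).$$
By \eqref{eq:bruhat}, $P=\kappa\tr\prod_j\left(\begin{smallmatrix}0&-\vep(b_j)\\1&\tilde y_j\end{smallmatrix}\right)$. For $r\ge3$, this expands as
\begin{equation}\label{eq:expand}
P=\kappa\Big(\prod_j\tilde y_j-\sum_j\vep(b_j)\prod_{l\ne j-1,j}\tilde y_l+\cdots\Big),
\end{equation}
where each remaining term omits at least four of the $\tilde y_l$.

For $J\subset\{1,\dots,r\}$, let $P_J$ be the coefficient of $\prod_{j\notin J}y_j$ in $P$, a polynomial in the variables indexed by $J$. Its top coefficient is $\kappa$. So there is a constant $y_0(P)\ge1$ such that
\begin{equation}\label{eq:large}
|P_J^\tau(y)|\asymp\prod_{j\in J}|y_j|\qquad\text{for all $J$ and $\tau$,}
\end{equation}
whenever the $|y_j|$, $j\in J$, are at least $y_0(P)$. We call such integer values {\bf large}. Suppose that we freeze some, but not all, of the variables at large values, and multiply out. By \eqref{eq:large} the top coefficient stays nonzero, so the result is the polynomial of a shorter chain.

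A chain in $\La$ is defined in the same way, with letters $g_i\in\La$, $i\in\Z/m$. We denote its polynomial by $Q(x)$. We call it {\bf generic} if $m\ge3$ and $\theta_i(g)^\sigma\ne\theta_i(g)$ for every $i$.

\subsection{Identities}\

\begin{lem}\label{lem:rigid}
Let $Q$ and $P$ be the polynomials of chains of lengths $m\ge3$ and $r$. Suppose that $P=Q(f_1,\dots,f_m)$, where the $f_i$ are nonconstant multilinear polynomials in disjoint sets of variables. Then $r=m$, and $f_i=\rho_iy_{\pi(i)}+s_i$ for a bijection $\pi$ which preserves or reverses the cyclic order. If $\pi$ is the identity, then
\begin{equation}\label{eq:rel}
s_i+\theta_i(g)=\rho_i\theta_i(b),\qquad\vep(g_i)=\rho_{i-1}\rho_i\,\vep(b_i).
\end{equation}
\end{lem}
\begin{proof}
The sets $I_i$ of variables of the $f_i$ partition $\{1,\dots,r\}$. Regard $\tilde f_i=f_i+\theta_i(g)$ as a polynomial in the $\tilde y_j$, and compare the two sides using \eqref{eq:expand}. On the right, only $\prod\tilde f_i$ contributes in degrees $r$ and $r-1$. Hence $\tilde f_i$ has nonzero top coefficient and no terms of degree $|I_i|-1$.

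Consider the monomial which omits exactly $\tilde y_j$ and $\tilde y_{j'}$, where $j\in I_i$, $j'\in I_{i'}$ and $i\ne i'$. It occurs on the left if and only if $j,j'$ are adjacent. It does not occur in $\prod\tilde f_i$. So it occurs on the right if and only if $I_i=\{j\}$, $I_{i'}=\{j'\}$, and $i,i'$ are adjacent. Every $I_i$ has an element adjacent to one outside it. Thus each $I_i$ is a singleton $\{\pi(i)\}$, and $\pi$ preserves adjacency. Moreover $\tilde f_i=\rho_i\tilde y_{\pi(i)}$, which is the first relation. The second follows from the coefficients in degrees $m$ and $m-2$.
\end{proof}

\begin{Def}
A {\bf match} of $Q$ with $P$ consists of an injection $\pi:\{1,\dots,m\}\to\{1,\dots,r\}$, large values for the $y_j$ with $j$ outside its image, and numbers $\rho_i\in\Q^\times$, $s_i\in\Q$, such that
$$Q(x)=P(y)\quad\text{identically when}\quad x_i=\rho_iy_{\pi(i)}+s_i.$$
The match {\bf contains} $x\in\Z^m$ if the corresponding $y_{\pi(i)}$ are integers. Its {\bf weight} is $\prod|\rho_i|^{-1}$.
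\end{Def}

Given a match, multiply out the frozen variables to get a chain of length $m$. Rotating or inverting a word does not change its trace, and inversion changes only the signs of the $\rho_i$. So by Lemma \ref{lem:rigid}, we may arrange that $\pi$ is the identity. We call the resulting $(b_i)$ the chain of the match.

\begin{lem}\label{lem:conj}
For each match there are affine maps $h_i,h_i'\in\PGL_2(k)$, $i\in\Z/m$, of slope $\rho_i$, such that
$$g_ih_i'=h_{i-1}b_i,\qquad u(x_i)h_i=h_i'u(y_i)$$
in $\PGL_2(k)$, whenever $x_i=\rho_iy_i+s_i$. Consequently
\begin{equation}\label{eq:conj}
g_1u(x_1)\cdots g_iu(x_i)\,h_i=h_0\,b_1u(y_1)\cdots b_iu(y_i).\qquad(1\le i\le m)
\end{equation}
\end{lem}
\begin{proof}
Take
$$h_i(z)=\alpha(g_{i+1})+\rho_i\big(z-\alpha(b_{i+1})\big),\qquad h_i'(z)=-\beta(g_i)+\rho_i\big(z+\beta(b_i)\big).$$
By \eqref{eq:bruhat}, the two identities reduce to the two relations \eqref{eq:rel}.
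\end{proof}

\section{Archimedean Technical Lemmas}\label{sec:arch}

\subsection{Traces with a Large Conjugate}\

The next lemma concerns $\G$ alone. It is the form of the observations of \cite{SW} and \cite{Mc2,Mc3} that we need.

\begin{lem}\label{lem:list}
Let $t$ denote a trace of $\G$ with $|t|>2$.
\begin{enumerate}
\item We have $|t^\sigma|\le|t|$. There is $c_0>0$ such that $|t^\sigma|\le(1-c_0)|t|$ when $|t|$ is sufficiently large.
\item For each $\eta>0$ there is a finite list of chains in $\G$ with the following property. If $|t^\sigma|\ge\eta|t|$ and $|t|$ is sufficiently large, then $t=P(y)$ for the polynomial $P$ of a chain in the list and some large $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a $\G$-invariant family of horoballs at the cusps, at pairwise distance at least $1$. Their complement is cocompact for $\G_1$. So by \eqref{eq:SP}, $\|dF\|\le1-c_1$ there, for some $c_1>0$. Let $\g$ have trace $t$, and let $\ell_0$ be the length of the part of one period of its axis lying outside the horoballs. Apply $F$ to the axis of a power of $\g$ lying in $\G_1$. This bounds the translation length of $\g^\sigma$:
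$$\ell(\g^\sigma)\le\ell(\g)-c_1\ell_0.$$
Since $\ell_0\ge\min(1,\ell(\g))$ and $|t^\sigma|\le2\cosh(\ell(\g^\sigma)/2)$, we get (1).

In (2), it follows that $\ell_0\ll_\eta1$. So the axis meets the horoballs, it meets boundedly many of them per period, and consecutive ones are at bounded distance. Write them as $p_jH_{\fa_j}$, $0\le j\le r$, where $H_\fa$ is the horoball at $\fa$, $p_j\in\G$, and $p_r=\g p_0$. Then $\g$ is conjugate to the product of the matrices $S_{\fa_{j-1}}^{-1}p_{j-1}^{-1}p_jS_{\fa_j}$. These have bounded nonzero lower left entries, so they lie in finitely many double cosets of $u(\Z)$. Thus $t=P(y)$ with $y\in\Z^r$, for one of finitely many chains.

If some $y_j$ is not large, absorb it into a letter; there are finitely many possibilities. Should the new letter have $c=0$, it equals $\pm u(n)$, and we merge the adjacent variables and move the sign to another letter. Either way the chain gets shorter. On repeating, we arrive at a large $y$ or at one of finitely many traces.
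\end{proof}

\subsection{Conjugates of Cusps}\

Call $b\in\G_{\fa\fb}$ {\bf reduced} if $c(b)\ne0$ and $\alpha(b),\beta(b)\in[0,1)$. Then $\|b\|\asymp|c(b)|$. The {\bf density} of a set of reduced elements is
$$\limsup_{\nu\downarrow1}\,(\nu-1)\sum_b|c(b)|^{-2\nu}.$$
It is subadditive. Eisenstein series and their constant terms have simple poles at $\nu=1$ \cite[Chapter 6]{Iw}. Hence the set of all reduced elements has positive finite density, and the set $\cV$ of first columns of $\G_{\fa\fb}$ satisfies
\begin{equation}\label{eq:eis}
\sum_{v\in\cV}|v|^{-2\nu}\ll(\nu-1)^{-1}.\qquad(1<\nu\le2)
\end{equation}
Let $H(b)$ be the largest absolute value of a Galois conjugate of $\alpha(b)$ or $\beta(b)$. All of this applies equally to $\La$.

\begin{lem}\label{lem:tight}
In $\G_{\fa\fb}$, and in $\La$, the density of the reduced elements with $H(b)>R$ tends to $0$ as $R\to\infty$.
\end{lem}
\begin{proof}
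As $\beta(b)=-\alpha(b^{-1})$, it suffices to treat $\alpha(b)^\tau$ for one embedding $\tau$. A reduced element is determined by its first column. Let $\cV_R$ consist of the $(a,c)\in\cV$ with $a/c\in[0,1)$ and $|(a/c)^\tau|>R$.

If $\delta\in\G_{\fa\fa}$ and $\delta\ne\pm I$, then $\delta\cV_R\cap\cV_R=\emptyset$ for large $R$. Indeed, either $\delta$ is a nontrivial integer translation, or $\delta^\tau$ maps a neighborhood of $\infty$ into a bounded set. So if $\mathcal F\subset\G_{\fa\fa}/\{\pm I\}$ is finite and $R$ is large, then
$$\sum_{\delta\in\mathcal F}\|\delta\|^{-2\nu}\sum_{v\in\cV_R}|v|^{-2\nu}\le\sum_{v\in\cV}|v|^{-2\nu}.$$
By \eqref{eq:eis}, the density in question is $\ll\big(\sum_{\mathcal F}\|\delta\|^{-2}\big)^{-1}$. This is as small as we please, since $\sum\|\delta\|^{-2}$ diverges over any lattice.
\end{proof}

We also need a standard consequence of mixing.

\begin{lem}\label{lem:HM}
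If a discrete group $\Delta<\SL_2(\R)$ is not a lattice, then it has $o(N^2)$ elements of norm at most $N$.
\end{lem}
\begin{proof}
Let $\phi\in L^2(\Delta\backslash\SL_2(\R))$ be the periodization of the indicator function of a compact neighborhood of $I$. On unfolding, the number of these elements is
$$\ll\int_{\|g\|\ll N}\langle g\phi,\phi\rangle\,dg.$$
The range has volume $O(N^2)$. There are no nonzero invariant vectors, so the integrand tends to $0$ at infinity by Howe--Moore \cite{HM}.
\end{proof}

\section{Arithmetic Technical Lemmas}\label{sec:arith}

In \S\S\ref{sec:wt}--\ref{sec:cover}, $Q$ is the polynomial of a generic chain in $\La$, and $P$ is that of a chain of length $r$.

\subsection{Summing the Weights}\label{sec:wt}\

\begin{lem}\label{lem:weights}
The sum of the weights of all matches of $Q$ with $P$ is finite.
\end{lem}
\begin{proof}
Fix $\pi$. Since $\rho_i$ and $s_i$ are rational, \eqref{eq:rel} gives
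$$\rho_i\big(\theta_i(b)-\theta_i(b)^\sigma\big)=\theta_i(g)-\theta_i(g)^\sigma\ne0.$$
So two consecutive letters of the chain of the match determine one $\rho_i$. By the second relation in \eqref{eq:rel}, any $m-1$ letters then determine all of the $\rho_i$. In particular, the frozen values determine the match.

Let $n=r-m$, and let $\mathcal E\subset\Z^n$ be the set of frozen values that occur. The top coefficient of the frozen polynomial is a fixed multiple of $\prod\rho_i$. By \eqref{eq:large} it has size $\prod|e_j|$ at $e\in\mathcal E$, and it changes when one $e_j$ changes. But changing one $e_j$ alters only one letter, and so cannot change the $\rho_i$. Hence no two points of $\mathcal E$ differ in exactly one coordinate.

If $n\le1$, then $|\mathcal E|\le1$. Otherwise, consider those $e$ whose last coordinate, say, is the largest in absolute value. Such an $e$ is determined by its other coordinates, and has weight $\ll\prod_{j<n}|e_j|^{-1-1/(n-1)}$. This is summable.
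\end{proof}

\subsection{Separation of Scales}\

Let $A$ be a sufficiently large integer in terms of $r$, $m$ and $k$, let $T\to\infty$ through the integers, and put
$$X_i=T^{A^{i-1}},\qquad\cB=\Z^m\cap\prod_{i=1}^m(X_i,2X_i].$$
A dyadic box in $\Z^r$ is given by fixing the signs of the $y_j$ and requiring $Y_j\le|y_j|<2Y_j$, with the $Y_j$ powers of $2$. Let $\tilde k$ be the Galois closure of $k$.

\begin{lem}\label{lem:scales}
For large $T$ and each dyadic box, there are $N_i,D_i\in\tilde k[y]$, taken from a finite list independent of $T$, with the following property. If $x\in\cB$, if $y$ is a large point of the box, and if $Q(x)=P(y)$, then
$$D_i(y)\ne0\quad\text{and}\quad x_i=N_i(y)/D_i(y).\qquad(1\le i\le m)$$
In particular, taking $P=Q$, we see that $Q$ is injective on $\cB$.
\end{lem}
\begin{proof}
Let $C=(r+m)[\tilde k:\Q]+1$ and $A\ge2C^{r+1}$. Fix $i<m$. The $r+1$ intervals $(Z,Z^C)$ with $Z=X_i^{2C^l}$, $0\le l\le r$, are disjoint and lie below $X_{i+1}$. Choose one containing no $Y_j$, and put
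$$P_i=P_{\{j:\,Y_j\le Z\}},\qquad Q_i=Q_{\{1,\dots,i\}}.$$
Put also $P_m=P$ and $Q_m=Q$, and let $Q_0$ be the top coefficient of $Q$. We claim that, at $(x,y)$,
\begin{equation}\label{eq:level}
P_i^\sigma Q_i-P_iQ_i^\sigma=0.\qquad(1\le i\le m)
\end{equation}
This is clear for $i=m$. For $i<m$ and every $\tau$, \eqref{eq:large} gives
$$P^\tau(y)=P_i^\tau(y)\prod_{Y_j>Z}y_j\cdot\big(1+O(Z^{-C})\big),$$
and similarly for $Q$. As $P^\sigma/P=Q^\sigma/Q$ at $(x,y)$, the left side of \eqref{eq:level} is $O(Z^{r+m-C})$. It lies in $\tilde k$, has bounded denominator, and its conjugates are $O(Z^{r+m})$. So its norm is $O(1/Z)$, and it vanishes.

Write $Q_i=Q_{i-1}x_i+R_i$. Then \eqref{eq:level} becomes
$$(P_i^\sigma Q_{i-1}-P_iQ_{i-1}^\sigma)\,x_i+(P_i^\sigma R_i-P_iR_i^\sigma)=0.$$
If the first bracket vanished, so would the second, giving $R_i/Q_{i-1}=R_i^\sigma/Q_{i-1}^\sigma$. By \eqref{eq:expand}, these ratios are $\theta_i(g)+O(1/T)$ and $\theta_i(g)^\sigma+O(1/T)$, contradicting genericity. So we may solve for $x_1,x_2,\dots,x_m$ in turn and clear denominators. The formulas depend only on the sets of indices defining the $P_i$.
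\end{proof}

\subsection{Covering by Matches}\label{sec:cover}\

Call a match {\bf rich} if it contains at least $|\cB|T^{-2/3}$ points of $\cB$. On any subset of $\cB$ of this size, each $x_i$ takes at least $T^{1/3}$ values.

\begin{prop}\label{prop:cover}
With $o(|\cB|)$ exceptions, every $x\in\cB$ such that $Q(x)=P(y)$ for some large $y$ is contained in a rich match.
\end{prop}
\begin{proof}
Suppose that there are $\gg|\cB|$ exceptions for arbitrarily large $T$, and choose a $y$ for each. By \eqref{eq:large}, $\prod|y_j|\asymp|\cB|$. So these $y$ lie in $O(\log^rT)$ dyadic boxes, each with $\asymp|\cB|$ points. They are distinct by Lemma \ref{lem:scales}. Hence they fill a proportion $\gg(\log T)^{-r}$ of one box.

Freeze the coordinates with $Y_j<T^{1/(2r)}$ at their most popular values. This leaves a set $\cS$ of exceptional solutions which fills a proportion $\gg(\log T)^{-r}$ of the box of the remaining variables. In particular $|\cS|\ge|\cB|T^{-2/3}$. A nonzero polynomial of bounded degree vanishes on a proportion $O(T^{-1/(2r)})$ of this box, and so cannot vanish on all of $\cS$. Therefore the rational functions $f_i=N_i/D_i$ of the remaining variables satisfy
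\begin{equation}\label{eq:PQf}
P=Q(f_1,\dots,f_m).
\end{equation}
None of them is constant, since each $x_i$ takes many values on $\cS$.

{\it Each $f_i$ is a polynomial.} After freezing, $N_i$ and $D_i$ have bounded degree and height $T^{O(1)}$. By Gelfond's lemma \cite[\S1.6]{BG}, the projective height of a factor of a polynomial is at most a constant, depending on the degree, times that of the polynomial. So $f_i=N/D$, where $N$ and $D$ are coprime, and their coefficients are integers of $\tilde k$ with conjugates of size $T^{O(1)}$.

Suppose that $D$ involves $y_j$. The resultant $\mathcal R$ of $N$ and $D$ with respect to $y_j$ is a nonzero polynomial in the other variables, and is a combination of $N$ and $D$ with integral polynomial coefficients. Discard the proportion $O(T^{-1/(2r)})$ of values of the other variables at which $\mathcal R$, or the leading coefficient of $D$ in $y_j$, vanishes. Fix any remaining value. At a point of $\cS$ we have $N=x_iD$, so the norm of $D$ divides that of $\mathcal R$, which is a nonzero integer of size $T^{O(1)}$. The norm of $D$ is a nonconstant polynomial in $y_j$. By the divisor bound, there are $T^{o(1)}$ choices of $y_j$. So $\cS$ fills a proportion at most $T^{-1/(2r)+o(1)}$ of its box, a contradiction.

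{\it The identity \eqref{eq:PQf} is a match.} Fix a remaining variable $y_j$, and let $I$ be the set of $i$ for which $f_i$ involves it. The coefficient of $\prod_{i\in I}x_i$ in $Q$ is nonzero on $\cB$ by \eqref{eq:large}, so it stays nonzero after substituting the $f_i$. Comparing degrees in $y_j$ in \eqref{eq:PQf} gives
$$1=\sum_{i\in I}\deg_{y_j}f_i.$$
Thus the $f_i$ are multilinear in disjoint sets of variables. By Lemma \ref{lem:rigid}, each is affine in a single variable. Its coefficients are rational, since it takes integer values at two different integers.

This match contains all of $\cS$, and so is rich. But $\cS$ consists of exceptions, which is absurd.
\end{proof}

\subsection{Everywhere Elliptic Words}\

Let $G$ be the restriction of scalars of $\SL_2$ from $k$ to $\Q$. Then $\La$ is Zariski dense in $G$ (see \cite[\S4]{Ku}). Indeed, it is dense in each complex factor, and no two factors are conjugate on $\La$ up to sign, because the squared traces generate $k$. Call an element of $\SL_2(k_\fp)$ {\bf elliptic} if it has no eigenvalue in $k_\fp$.

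\begin{lem}\label{lem:ell}
There are $w_1,\dots,w_n\in\La$, and for each prime $p$ a point $z^{(p)}\in\Z_p^n$, such that
$$E_p:=\prod_{i=1}^nw_i\,u(z_i^{(p)})\,w_i^{-1}$$
is elliptic at every $\fp\mid p$. For all but finitely many $p$, it is integral, with irreducible characteristic polynomial modulo every $\fp\mid p$.
\end{lem}
\begin{proof}
By Zariski density, the $\Q$-span of the $\La$-conjugates of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ is an ideal of $\mathfrak{sl}_2(k)$, and hence is everything. Choose $w_1,\dots,w_e$ giving a $\Q$-basis, where $e=\dim G$. The map $\Phi(z)=\prod_{i\le e}w_iu(z_i)w_i^{-1}$ has invertible differential at $0$. So $\Phi(\Z_p^e)$ contains a neighborhood of $I$ in $\prod_{\fp\mid p}\SL_2(k_\fp)$. Any such neighborhood contains an element which is elliptic in each factor.

For large $p$, the Jacobian of $\Phi$ is nonzero at all but $O(p^{e-1})$ points of $\mathbb F_p^e$. On these points $\Phi$ is boundedly many to one, by B\'ezout's theorem. So its image $B$ fills a proportion $\gg1$ of $G(\mathbb F_p)=\prod_{\fp\mid p}\SL_2(\cO/\fp)$. By \cite{Go,NP}, if the nontrivial representations of a finite group have dimension at least $D$, then any subset of proportion greater than $D^{-1/3}$ has triple product equal to the whole group. Here $D\ge(p-1)/2$, so $B^3=G(\mathbb F_p)$ for large $p$. It therefore suffices to repeat the list $w_1,\dots,w_e$ three times.
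\end{proof}

\section{Local Analysis}\label{sec:local}

\begin{thm}\label{thm:local}
There are a finite set $\mathcal P\subset\Q^\times$ and a fractional ideal $\ff\supset\mathcal P$ of $k$ with the following property. Every $g\in\La$ with $c(g)\ne0$ can be written in $\PGL_2(k)$ as
$$g=h\,b\,h'^{-1},$$
where $b$ lies in some $\G_{\fa\fb}$, and both $h$ and $h'$ have the form $z\mapsto\rho z+s$ with $\rho\in\mathcal P$ and $s\in\ff$.
\end{thm}
\begin{proof}
{\bf Step 1: The chain.} Form a cyclic sequence $v_1,\dots,v_m$ in $\La$ from the list $g,w_1,\dots,w_n,I$ by inserting two new elements into each of its $n+1$ gaps. Thus $v_1=g$ and $v_m=I$. Put $g_i=v_{i-1}^{-1}v_i$, so that $g_1=g$ and
$$W(x):=g_1u(x_1)\cdots g_mu(x_m)=\prod_{i=1}^mv_iu(x_i)v_i^{-1}.$$
We have $c(g_i)\ne0$ when $v_{i-1}\infty\ne v_i\infty$, and
$$\theta_i(g)=v_i^{-1}v_{i+1}\infty-v_i^{-1}v_{i-1}\infty.$$
Every $v_i$ has an inserted neighbor, whose identity and $\sigma$ components vary independently in $G(\C)$. So each condition for $(g_i)$ to be a generic chain holds on a nonempty Zariski open set of choices of the inserted elements. By Zariski density, we can meet them all. Let $Q=\tr W$.

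\medskip
{\bf Step 2: Matches which are good at $p$.} Let $x^{(p)}\in\Z_p^m$ agree with $z^{(p)}$ at the positions of the $w_i$, and vanish elsewhere. Then $W(x^{(p)})=E_p$, which does not depend on $g$.

Let $\fp\mid p$. Being elliptic, $E_p$ fixes no end of the Bruhat--Tits tree of $\PGL_2(k_\fp)$, so its fixed vertices form a nonempty finite subtree. For almost all $\fp$, this is just the standard vertex. Since fixed sets are connected, every element close enough to $E_p$ has the same fixed vertices. Choose $n_p$ so that this applies to $W(x)$, at all $\fp\mid p$, whenever
$$x\equiv x^{(p)}\pmod{p^{n_p}}.$$
Call a match {\bf good at $p$} if it contains such an $x$.

Take a match which is good at $p$. By \eqref{eq:conj}, $h_0^{-1}W(x)h_0$ lies in some $\G_{\fa\fa}$. This group has bounded denominators, so it fixes a vertex $o$, which we may take to be the standard one for almost all $\fp$. Then $h_0o$ is fixed by $E_p$. By Lemma \ref{lem:conj}, each $h_i$ and $h_i'$ lies in some $\La h_0\G_{\fa\fb}$. It follows that
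\begin{equation}\label{eq:compact}
h_i,\ h_i'\in\mathcal K_\fp,\qquad(\fp\mid p)
\end{equation}
where $\mathcal K_\fp\subset\PGL_2(k_\fp)$ is a compact set, independent of $g$ and of the match, and equal to $\PGL_2(\cO_\fp)$ for almost all $\fp$.

The product of two entries of a matrix, divided by its determinant, is a continuous function on $\PGL_2$. So if $z\mapsto\rho z+s$ lies in $\mathcal K_\fp$, then $\rho$, $\rho^{-1}$ and $s$ are bounded at $\fp$, and they are integral for almost all $\fp$. In particular, there is a fixed integer $q_0\ge1$ such that $|\mathrm{ord}_p\,\rho_i|\le\mathrm{ord}_p\,q_0$ for every match which is good at $p$.

\medskip
{\bf Step 3: One match is good at every $p$.} On $\cB$ we have $|Q^\sigma(x)|\asymp|Q(x)|\asymp|\cB|$, with constants independent of $A$. Take the corresponding finite list of polynomials $P$ from Lemma \ref{lem:list}(2), and choose $A$ large enough for all of them and for $Q$. From now on, we consider only matches with these $P$.

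The polynomial $Q$ is injective and of constant sign on $\cB$. So by \eqref{eq:hyp}, $Q(x)$ is a trace of $\G$ for all but $o(|\cB|)$ points of $\cB$. By Proposition \ref{prop:cover}, all but $o(|\cB|)$ points lie in rich matches.

Fix $p_0$, and let $q=\prod_{p\le p_0}p^{n_p}$. The conditions $x\equiv x^{(p)}\pmod{p^{n_p}}$, $p\le p_0$, define a class modulo $q$, which has $(1+o(1))|\cB|/q^m$ points in $\cB$. Consider a rich match meeting this class. It is good at all $p\le p_0$. On it, $x_i$ runs over a progression whose difference $a_i\geq|\rho_i|$ is the numerator of $|\rho_i|$. We have $\gcd(a_i,q)\le q_0$ by Step 2, and $a_i\ll X_iT^{-1/3}$ by richness. So for large $T$, the number of points of $\cB$ lying in both the class and the match is at most
$$\prod_i\frac{2X_i}{\mathrm{lcm}(a_i,q)}\le(2q_0)^m\,\frac{|\cB|}{q^m}\prod_i|\rho_i|^{-1}.$$
Letting $T\to\infty$, we find that the matches which are good at all $p\le p_0$ have total weight at least $(2q_0)^{-m}$.

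This bound does not depend on $p_0$, and the total weight of all matches is finite by Lemma \ref{lem:weights}. Hence some match is good at every prime. For this match, $g=g_1=h_0b_1h_1'^{-1}$, and \eqref{eq:compact} holds at every $\fp$. This confines the rational slopes to a finite set and the translation parts to a fractional ideal, both independent of $g$.
\end{proof}

\section{Global Analysis}\label{sec:global}

\subsection{Proof of Theorem \ref{thm:main2}}\

By Lemma \ref{lem:tight}, there is $R_0$ such that the set $\cG$ of reduced $g\in\La$ with $H(g)\le R_0$ has positive density. Write each $g\in\cG$ as $hbh'^{-1}$ using Theorem \ref{thm:local}, with $h(z)=\rho z+s$ and $h'(z)=\rho'z+s'$. Since $\mathcal P\subset\ff$, we may absorb integer translations into $h$ and $h'$, and assume that $b$ is reduced. By \eqref{eq:bruhat},
\begin{equation}\label{eq:gb}
\alpha(g)=\rho\,\alpha(b)+s,\qquad\beta(g)=\rho'\beta(b)-s',\qquad\vep(g)=\rho\rho'\vep(b).
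\end{equation}
In particular $|c(b)|\asymp|c(g)|$.

A coset of $\ff$ in $k$ has a uniformly bounded number of elements whose conjugates are all at most $R_0$ in size. Also, $\alpha(g)$, $\beta(g)$ and $\vep(g)$ determine $g$ up to sign. So the map $g\mapsto b$ is boundedly many to one on $\cG$. Now apply Lemma \ref{lem:tight} to $\G$. If $R_1$ is large enough, then the $g\in\cG$ with $H(b)\le R_1$ still have positive density.

For these $g$, \eqref{eq:gb} bounds all conjugates of $s,s'\in\ff$, so only finitely many $h$ and $h'$ occur. Hence a single choice of $h,h',\fa,\fb$ serves for a subset $\cG'\subset\cG$ of positive density. Fixing $g_0\in\cG'$, we have
$$\cG'g_0^{-1}\subset\Delta:=\La\cap h\G_{\fa\fa}h^{-1}.$$
If $\Delta$ had $o(N^2)$ elements of norm at most $N$, then $\cG'$ would have density zero, because $\|gg_0^{-1}\|\asymp|c(g)|$. By Lemma \ref{lem:HM}, $\Delta$ is a lattice. So it has finite index both in $\La$ and in a conjugate of $\G$.\qed

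\subsection{Proof of Theorem \ref{thm:main1}}\label{sec:last}\

Let $M'=\La\backslash\bH$ have the same length set as $M$. Then $\La$ has integral traces. Passing to finite index subgroups without elliptic elements, we see that the two invariant trace fields agree.

\medskip
{\bf Case $k=\Q$:} Here we follow Reid \cite{Re1}. By \cite{Ta}, both groups are arithmetic, and $\G$ is commensurable with $\SL_2(\Z)$. So the eigenvalues of squares of elements of $\La$ generate every real quadratic field, and each of these fields embeds in the quaternion algebra of $\La$. This algebra is then unramified at every prime, and $\La$ too is commensurable with $\SL_2(\Z)$.

\medskip
{\bf Case $k\ne\Q$:} By Theorem \ref{thm:main2}, it suffices to show that $M'$ has a cusp. Suppose that it is compact. Replace $\La$ by a finite index subgroup with traces in $k$ and no elliptic elements, and extend $\sigma$ to an automorphism of $\C$. All traces of $\La$ are traces of $\G\cap\SL_2(k)$, so $|\tr g^\sigma|\le|\tr g|$ on $\La$ by Lemma \ref{lem:list}(1). The entries of $g^\sigma$ are fixed linear combinations of the $\tr(ge)^\sigma$, where $e$ runs over four linearly independent elements of $\La$. Hence
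\begin{equation}\label{eq:norm}
\|g^\sigma\|\ll\|g\|.\qquad(g\in\La)
\end{equation}

The traces of $\G$ include a nonconstant arithmetic progression in $k$. Take the corresponding geodesics in $M'$, and then bounded powers. We obtain $g\in\La$ with $|\tr g|\to\infty$ and $|\tr g^\sigma|\gg|\tr g|$. After conjugating in $\La$, the axis of $g$ passes within bounded distance of a base point. Let $v$ and $w$ be unit expanding eigenvectors of $g$ and $g^\sigma$. By compactness, we can follow the axis of $g^{-1}$ in unit steps by orbit points. This gives $p_0=I,p_1,\dots,p_n=g$ in $\La$, with $n=\lfloor\ell(g)\rfloor$, such that
$$\|p_jp_i^{-1}\|\asymp\frac{|p_jv|}{|p_iv|}\asymp e^{(j-i)/2}.\qquad(i\le j)$$
Put $r_j=|p_j^\sigma w|/|p_jv|$. By \eqref{eq:norm}, $r_j\ll r_i$ for $i\le j$. Since $r_0=1$ and $r_n\gg1$, every $r_j\asymp1$.

So the triples consisting of $r_j$ and the lines through $p_jv$ and $p_j^\sigma w$ stay in a compact set. As $n\to\infty$, we can choose $i<j$ with $j-i\to\infty$ whose triples are at distance $o(1)$. Let $\delta=p_jp_i^{-1}$ and $\lambda=|p_jv|/|p_iv|$. The matrix $\delta/\lambda$ is bounded, has determinant $o(1)$, and sends a unit vector to a unit vector in nearly the same line. Any limit of it has one eigenvalue of modulus $1$ and one equal to $0$. Thus $|\tr\delta|\sim\lambda$. The same reasoning gives
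$$|\tr\delta^\sigma|\sim\lambda r_j/r_i\sim\lambda.$$
Since $\lambda\to\infty$, this contradicts Lemma \ref{lem:list}(1).\qed

\end{document}
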